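# The Schoen–Yau theorem and the Bochner–Eells–Sampson inequality on RCD(K,∞) spaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the Bochner–Eells–Sampson inequality for the energy density of harmonic maps from RCD(K,∞) spaces to CAT(0) spaces. This answers a question posed by Gigli for RCD(K,N) spaces. We deduce a Schoen–Yau Liouville theorem with no dimension bound, locally CAT(0) targets, and Ricci curvature positive only in a spectral sense. We also treat the equality case: equivariant harmonic maps of finite energy from locally compact RCD(0,∞) spaces are totally geodesic and have flat image.

## 1. Introduction

### Previous results

Let $u$ be a harmonic map from a manifold with $\mathrm{Ric}\ge K$ to a nonpositively curved manifold. Eells and Sampson [ES] showed that
$$\tfrac12\Delta|du|^2\ge \big|\nabla|du|\big|^2+K|du|^2. \tag{1}$$
Throughout, **$|du|$ is the Hilbert–Schmidt norm**, so $|du|^2$ is the energy density. Suppose $K=0$, the source is complete and the energy is finite. Then $u$ is totally geodesic if the source is compact [ES], and constant otherwise (Schoen–Yau [SY]).

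Sinaei [Si, Theorems 1.3 and 1.4] extended the Schoen–Yau theorem to smooth $n$-pseudomanifolds with nonnegative synthetic Ricci curvature. She assumed that $|du|$ is locally bounded when the target is a manifold, and that $|du|\in L^1$ when it is CAT(0). The strongest related results that we know of are the following.

* For smooth or polyhedral sources and singular targets, Bochner inequalities for the energy density are due to Korevaar–Schoen [KS], Serbinowski [Se], Freidin [F] and Freidin–Zhang [FZ]. Hua–Liu–Xia [HLX] proved Liouville theorems for smooth weighted sources and globally CAT(0) targets.
* For RCD(K,N) sources with $N<\infty$ and CAT(0) targets, Gigli [G3] and Mondino–Semola [MS] proved that harmonic maps are locally Lipschitz. They also proved a Bochner inequality for the *operator norm* $\operatorname{lip}u$. The inequality of [MS] is (1) with $\operatorname{lip}u$ in place of $|du|$. With Yau's cutoff argument it gives the Schoen–Yau theorem on RCD(0,N) spaces, so it already removes Sinaei's extra assumptions under CD(0,n).
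* Gennaioli [Ge] extended this to small balls in CAT(κ) spaces, and Han–Zhang–Zhu [HZZ] extended it to the heat flow. Both treat $N<\infty$ and $\operatorname{lip}u$.

Gigli [G3, end of §1] asks whether the Bochner–Eells–Sampson inequality for the energy density holds on RCD(K,N) spaces.

### New results

Let $(X,d,m)$ be an RCD(K,∞) space with full support. Let $P_t=e^{t\Delta}$, and let $H_t$ be the heat flow on 1-forms [G1], which we identify with vector fields. For a bounded Borel function $k\ge K$, we write $\mathrm{Ric}\ge k$ to mean
$$|H_tV|\le e^{t(\Delta-k)}|V|\qquad\text{for all }V\in L^2(TX),\ t>0. \tag{2}$$
By Braun's theorem [B], **(2) always holds with $k\equiv K$**. On a complete weighted manifold with Bakry–Émery tensor at least $k$, it is the classical Hess–Schrader–Uhlenbrock inequality. Synthetic variable bounds are discussed in [B].

Targets are complete and separable. Harmonic means locally energy minimizing; precise definitions are in §2.

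**Theorem 1 (Bochner inequality).** Let $X$ be RCD(K,∞) with $\mathrm{Ric}\ge k$, let $\Omega\subset X$ be open, and let $Y$ be CAT(0). If $u:\Omega\to Y$ is harmonic, then $|du|\in W^{1,2}_{\rm loc}(\Omega)$ and, locally in the weak sense,
$$\tfrac12\Delta|du|^2\ge\big|\nabla|du|\big|^2+k|du|^2 .$$

**Theorem 2 (Liouville theorem).** Let $X$ be RCD(K,∞) with $\mathrm{Ric}\ge k$. Assume one of the following:

* $X$ is locally compact, $Y$ is a locally CAT(0) length space, and $u:X\to Y$ is continuous and harmonic;
* $Y$ is CAT(0), and $u:X\to Y$ minimizes energy on every ball.

Suppose that $u$ has finite energy and that
$$\int(|\nabla\varphi|^2+k\varphi^2)\,dm>0\qquad\text{for all }0\ne\varphi\in W^{1,2}(X). \tag{3}$$
Then $u$ is constant. In particular this holds on every RCD(0,∞) space of infinite measure.

**Theorem 3 (equality case).** Let $X$ be a locally compact RCD(0,∞) space. Let a discrete group $\Gamma$ act freely and properly on $X$ by measure-preserving isometries, and isometrically on a CAT(0) space $Y$. Let $u:X\to Y$ be an equivariant harmonic map with $\int_{X/\Gamma}|du|^2<\infty$. Then:

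* $|du|$ is constant and $u$ has a Lipschitz representative;
* $u$ maps every constant-speed geodesic to a constant-speed geodesic;
* $u(X)$ is isometric to a convex subset of a Hilbert space.

If $X/\Gamma$ has infinite measure, then $u$ is constant.

For example, let $M$ be RCD(0,N) with $N<\infty$. Its universal cover is RCD(0,N) and simply connected [MW, W]. So every continuous harmonic map of finite energy from $M$ to a locally CAT(0) length space is totally geodesic.

Theorem 1 is new already for $N<\infty$ and $k\equiv K$, where it answers Gigli's question. Theorem 2 goes beyond the consequences of [G3, MS] in two ways: it needs no dimension bound, and $k$ may change sign. Without a dimension bound, infinite measure cannot be replaced by noncompactness, as the projection $S^1\times(\mathbb R,e^{-x^2}dx)\to S^1$ shows. Pseudomanifolds satisfying CD(0,n) are RCD(0,n), so they are covered. We do not treat the alternative MCP hypothesis allowed in [Si, Theorem 1.3].

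The main step is a pointwise estimate for the resolvent of the energy (Theorem 9). We prove it by iterating barycentres, an idea of Jost [J] and Sturm [St3]. Sturm controlled Lipschitz constants along such iterations by Wasserstein contraction. We control the whole pullback metric, using the heat kernel on 1-forms. A sharp dimension-free inequality (Lemma 7) then shows that the iteration approximates the variational resolvent.

## 2. Preliminaries

### 2.1. The source

Put $K^-=\max(-K,0)$ and fix $x_*\in X$. Integrals are with respect to $m$.

We use the first-order calculus of [G1]. The module $L^2(TX)$ consists of the $L^2$ sections of a measurable field of separable Hilbert spaces $T_x$. Fix a measurable orthonormal frame $(b_i)$, with $b_i(x)=0$ for $i>\dim T_x$. We have $\nabla P_tf=H_t\nabla f$ for $f\in W^{1,2}$.

We use the following known facts.

**(A)** [AGS2, AGMR] $P_t$ has a symmetric probability kernel $p_t(x,y)$. The measure $p_t(x,\cdot)m$ has finite second moment, is $W_2$-continuous in $x$, and tends to $\delta_x$ as $t\to0$. The function $e^{-Cd(x_*,\cdot)^2}$ is integrable for some $C$. A function that is Sobolev on bounded sets and satisfies $|\nabla f|\le L$ has an $L$-Lipschitz representative.

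**(B)** Reverse Poincaré inequality [AGS3]: for $f\in L^2$,
$$2te^{-2K^-t}|\nabla P_tf|^2\le P_t(f^2)-(P_tf)^2 .$$

**(C)** [AGS1, Theorem 4.20] Let $\rho_0\ge0$ be bounded with bounded support, and put $\rho_s=P_s\rho_0$. The second moments of $\rho_s$ are locally bounded in $s$, and $\int_0^t\int|\nabla\rho_s|^2/\rho_s<\infty$. Hence the identity
$$\int\psi(\rho_t-\rho_0)=-\int_0^t\!\!\int\langle\nabla\psi,\nabla\rho_s\rangle\,ds, \tag{4}$$
valid for $\psi\in\mathbb R+W^{1,2}$, extends by cutoffs to functions $\psi$ that are Lipschitz on bounded sets with $|\nabla\psi|\le C(1+d(x_*,\cdot))$.

**(D)** Regular Lagrangian flows [AT, G2]. Let $V=\nabla h$, where $h,\Delta h\in W^{1,2}\cap L^\infty$ and $|\nabla h|\in L^\infty$. There are maps $\Phi_s:X\to X$, $0\le s\le1$, with $(\Phi_s)_*m\le Cm$ and
$$f\circ\Phi_s-f=\int_0^s\langle\nabla f,V\rangle\circ\Phi_r\,dr\qquad(f\in W^{1,2}).$$
Such functions $h$ are dense in $W^{1,2}$. So there is a countable family $\mathcal V$ of such fields whose values are dense in $T_x$ for a.e. $x$.

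**(E)** Suppose $K=0$. For bounded $g\ge0$ and $p>1$, Wang's Harnack inequality holds [L]:
$$(P_tg(x))^p\le P_t(g^p)(y)\,\exp\frac{p\,d(x,y)^2}{4(p-1)t}.$$
In particular $p_t(x,\cdot)>0$ a.e. For locally compact $X$ we also use the Davies–Gaffney bound [St1]:
$$\int_{A'}P_t1_A\le\sqrt{m(A)m(A')}\,e^{-d(A,A')^2/4t}.$$

Let $S^2$ be the class of functions that are Sobolev on bounded sets and have $|\nabla f|\in L^2$. Locality of the gradient and Mazur's lemma give the following principle.

**(L)** Let $N(x,\cdot)$ be a measurable field of seminorms with $N(x,w)\le G(x)|w|$, where $G\in L^2$. Consider the functions $f\in S^2$ satisfying $|\langle\nabla f(x),w\rangle|\le N(x,w)$ for a.e. $x$ and all $w$. This class is stable under adding constants, changing sign, finite maxima and minima, and $L^2$ convergence on bounded sets.

### 2.2. The target

Let $Y$ be CAT(0), with a base point $o$ and a dense sequence $(y_j)$. Write $[p,q]_s$ for the point at fraction $s$ of the geodesic from $p$ to $q$. We use Reshetnyak's quadrilateral comparison [KS, §2.1] and its consequence
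$$d^2(p,z)+d^2(q,z')-d^2(q,z)-d^2(p,z')\le2d(p,q)d(z,z'). \tag{5}$$
In particular, in any quadrilateral the sum of the squared diagonals is at most the sum of the squared sides.

The barycentre map is 1-Lipschitz for the distance $W_1$. If $\nu$ has finite second moment and $q=\operatorname{bar}\nu$, then
$$\int d^2(p,\cdot)\,d\nu\ge d^2(p,q)+\int d^2(q,\cdot)\,d\nu\qquad(p\in Y). \tag{6}$$
Both facts are in [St2].

### 2.3. Energy

Let $L^2(X;Y)$ be the complete CAT(0) space of maps with $d(u,o)\in L^2$. Such a map is *Sobolev* if $d(u,y_j)\in S^2$ for all $j$ and $G_u:=\sup_j|\nabla d(u,y_j)|\in L^2$. Its metric differential is the seminorm
$$n_u(x,w)=\sup_j|\langle\nabla d(u,y_j)(x),w\rangle|,\qquad w\in T_x .$$
Every 1-Lipschitz function $\phi$ on $Y$ equals $\inf_j(\phi(y_j)+d(\cdot,y_j))$. So (L) gives $|\langle\nabla(\phi\circ u),w\rangle|\le n_u(w)$. Also $n_u=n_v$ a.e. on $\{u=v\}$.

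The next lemma is essentially contained in [GPS, GT1, GT2]. We include a proof that needs no dimension bound.

**Lemma 4.** Let $u$ be Sobolev.

1. For $V\in\mathcal V$, we have $d(u\circ\Phi_s,u)/s\to n_u(V)$ in $L^2$ as $s\to0$.
2. For a.e. $x$ there is a nonnegative symmetric operator $\pi_u(x)$ on $T_x$ with $n_u(x,w)^2=\langle\pi_u(x)w,w\rangle$.

*Proof.* By (D) and density, $g\circ\Phi_s\to g$ in $L^2$ for every $g\in L^2$. Hence $(f\circ\Phi_s-f)/s\to\langle\nabla f,V\rangle$ in $L^2$ for $f\in\mathbb R+W^{1,2}$. With $f_j=d(u,y_j)$,
$$\max_{j\le J}|f_j\circ\Phi_s-f_j|\le d(u\circ\Phi_s,u)\le\int_0^sn_u(V)\circ\Phi_r\,dr .$$
Divide by $s$, let $s\to0$, and then let $J\to\infty$. This proves part 1.

Part 1 implies $|\langle\nabla(\phi\circ u),w\rangle|\le(\operatorname{lip}\phi)(u)\,n_u(w)$ for Lipschitz $\phi$. Consider the finite measure
$$\mu=u_*\big((e^{-Cd(x_*,\cdot)^2}+G_u^2)m\big)$$
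on $Y$. Let $\phi$ be bounded and Lipschitz, and let $|D\phi|_\mu$ be its minimal relaxed gradient. There are Lipschitz functions $\phi_i\to\phi$ with $\operatorname{lip}\phi_i\to|D\phi|_\mu$, both in $L^2(\mu)$ [AGS1]. Passing to weak limits gives
$$|\langle\nabla(\phi\circ u),w\rangle|\le|D\phi|_\mu(u)\,n_u(w).$$

A CAT(0) space with any finite Borel measure is infinitesimally Hilbertian [DGPS]. So, for a.e. $x$, the seminorm $\phi\mapsto|D\phi|_\mu(u(x))$ satisfies the parallelogram law on the rational span of the functions $\min(d(\cdot,y_j),l)$, $l\in\mathbb N$. These generators have seminorm at most 1. Thus $n_u(x,w)$ is exactly the dual norm of the functional $\phi\mapsto\langle\nabla(\phi\circ u)(x),w\rangle$. This functional is linear in $w$, and part 2 follows. ∎

Define
$$|du|^2=\operatorname{tr}\pi_u=\sum_in_u(b_i)^2,\qquad E(u)=\int|du|^2 .$$
Let $\mathcal E$ be the class of Sobolev maps with $E(u)<\infty$, and put $E=\infty$ elsewhere. Note that $G_u\le|du|$. On RCD(K,N) spaces, $|du|^2$ is the Korevaar–Schoen energy density up to a dimensional constant [GT1].

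A map *minimizes energy on a ball $B$* if it agrees on $B$ with some $\tilde u\in\mathcal E$ such that $E(\tilde u)\le E(v)$ for all $v\in\mathcal E$ equal to $\tilde u$ outside $B$. It is *harmonic* if every point is the centre of such a ball. The usual local minimizers have this property: take $\tilde u=[o,u]_\chi$ for a Lipschitz cutoff $\chi$. For a continuous map into a locally CAT(0) space, the definition is applied in small closed convex CAT(0) balls of the target.

**Lemma 5.** Let $u_i\in\mathcal E$ and $u_i\to u$ in $L^2$. If $|du_i|\le g_i$ and $g_i\rightharpoonup g$ in $L^2$, then $u\in\mathcal E$ and $|du|\le g$. In particular, $E$ is lower semicontinuous.

*Proof.* Pass to a subsequence such that $n_{u_i}(b_l)\rightharpoonup N_l$ for every $l$. Mazur's lemma gives $(\sum_lN_l^2)^{1/2}\le g$. Since $\nabla d(u_i,y_j)\rightharpoonup\nabla d(u,y_j)$, we get $G_u\le g$ and $n_u(b_l)\le N_l$. ∎

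The following formulas are versions of those in [KS, §2.4].

**Lemma 6.** Let $u,v\in\mathcal E$ and $P\in Y$. Put $r=d(u,v)$ and $\psi=d^2(u,P)$. Let $\sigma:X\to[0,1]$ be Lipschitz with bounded support. Then the maps below lie in $\mathcal E$, and a.e.
$$|d[u,v]_\sigma|\le(1-\sigma)|du|+\sigma|dv|+r|\nabla\sigma|, \tag{7}$$
$$|d[u,P]_\sigma|^2\le(1-\sigma)^2|du|^2-(1-\sigma)\langle\nabla\sigma,\nabla\psi\rangle+\psi|\nabla\sigma|^2, \tag{8}$$
$$|d[u,v]_\sigma|^2+|d[v,u]_\sigma|^2\le|du|^2+|dv|^2-2\sigma(1-\sigma)|\nabla r|^2-\langle\nabla\sigma,\nabla((1-2\sigma)r^2)\rangle. \tag{9}$$
Inequality (7) also holds for constant $\sigma$, so $E$ is convex.

*Proof.* Let primes denote values at a second point. Convexity of the distance gives
$$d([u,v]_\sigma,[u',v']_{\sigma'})\le(1-\sigma')d(u,u')+\sigma'd(v,v')+r|\sigma-\sigma'|.$$
Applied along curves, this shows that the interpolations are Sobolev, with weak upper gradient $G_u+G_v+r|\nabla\sigma|$. The same argument applies with $v\equiv P$. Triangle comparison gives, with $a=1-\sigma$,
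$$d^2([u,P]_\sigma,[u',P]_{\sigma'})\le aa'd^2(u,u')+(a-a')(a\psi-a'\psi').$$
Reshetnyak's comparison with a planar quadrilateral having the same side lengths gives
$$\begin{aligned}d^2([u,v]_\sigma,[u',v']_{\sigma'})+d^2([v,u]_\sigma,[v',u']_{\sigma'})\le{}&d^2(u,u')+d^2(v,v')-(\sigma+\sigma'-2\sigma\sigma')(r-r')^2\\&-(\sigma-\sigma')\big((1-2\sigma)r^2-(1-2\sigma')r'^2\big).\end{aligned}$$
Indeed, in the plane this is an identity when $(r-r')^2$ is replaced by the larger quantity $|(v-u)-(v'-u')|^2$.

Take the two points to be $x$ and $\Phi_s(x)$. Divide the first inequality by $s$ and the other two by $s^2$. Apply Lemma 4 along a sequence $s\to0$ for which all convergences hold a.e. This gives inequalities between metric differentials in each direction $V(x)$, $V\in\mathcal V$, and hence in all directions. Sum over the frame, using Minkowski's inequality for (7). ∎

For $f\in\mathcal E$ and $\tau>0$, let $J_\tau f$ be the minimizer of
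$$v\mapsto E(v)+\tau^{-1}\int d^2(v,f).$$
It exists and is unique, since $E$ is convex and lower semicontinuous on a complete CAT(0) space [M].

Let $u=J_\tau f$, and let $\eta\ge0$ be Lipschitz with bounded support. Compare $u$ with $[u,P]_\sigma$, where $\sigma=s\eta$. Use (8) and
$$d^2([u,P]_\sigma,f)\le(1-\sigma)d^2(u,f)+\sigma d^2(P,f)-\sigma(1-\sigma)d^2(u,P).$$
The terms of first order in $s$ give
$$-\int\langle\nabla\eta,\nabla d^2(u,P)\rangle\ge\int\eta\Big(2|du|^2+\frac{d^2(u,f)+d^2(u,P)-d^2(f,P)}{\tau}\Big). \tag{10}$$
In the same way, a harmonic map satisfies, locally in the weak sense,
$$\Delta d^2(u,P)\ge2|du|^2. \tag{11}$$

## 3. A sharp heat-kernel inequality

The next lemma plays the role of the subpartition lemma of [KS]. We need it in two situations:

* $u\in\mathcal E$, $\Gamma$ is trivial and $F=X$;
* $X$, $Y$ and $\Gamma$ are as in Theorem 3, $u$ is Lipschitz and equivariant, and $F$ is a Borel fundamental domain.

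In both, assume $E_F:=\int_F|du|^2<\infty$.

**Lemma 7.** For $t>0$,
$$\int_F\int_Xd^2(u(x),u(y))\,p_t(x,y)\,dm(y)\,dm(x)\le2te^{2K^-t}E_F. \tag{12}$$
Moreover, let $A_1,\dots,A_J\subset F$ be disjoint bounded Borel sets and put $\rho_j=P_s1_{A_j}$. Then
$$\sum_j\int_X\frac{n_u(\nabla\rho_j)^2}{\rho_j}\le\frac{e^{2K^-s}}{2s}E_F, \tag{13}$$
where the integrand is zero on $\{\rho_j=0\}$.

*Proof.* First consider any finite family of disjoint bounded Borel sets $A_j\subset X$. Apply (B) to $\sum c_j1_{A_j}$ with rational $c_j$. Almost everywhere, for all $c$,
$$\Big|\sum_jc_j\nabla\rho_j\Big|^2\le\frac{e^{2K^-s}}{2s}\sum_jc_j^2\rho_j .$$
So the operator $S:c\mapsto\sum_jc_j\nabla\rho_j/\sqrt{\rho_j}$ satisfies $\|S\|^2\le e^{2K^-s}/2s$. Therefore
$$\sum_j\frac{n_u(\nabla\rho_j)^2}{\rho_j}=\|\pi_u^{1/2}S\|_{HS}^2\le\frac{e^{2K^-s}}{2s}|du|^2 .$$
Now let $A_j\subset F$. Apply this bound to the finite subfamilies of $\{\gamma A_j\}_{\gamma,j}$ and integrate over $F$. By equivariance, the integral over $F$ of the term for $\gamma A_j$ equals the integral over $\gamma^{-1}F$ of the term for $A_j$. This proves (13).

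Choose points $Q_j\in Y$ and $l>0$. Put $\psi_j=\min(d(u,Q_j),l)^2$ and $\Psi(s)=\sum_j\int\psi_jP_s1_{A_j}$. We have $|\langle\nabla\psi_j,w\rangle|\le2\psi_j^{1/2}n_u(w)$. So (4), Cauchy–Schwarz and (13) give
$$\Psi'(s)\le2\Psi(s)^{1/2}e^{K^-s}(E_F/2s)^{1/2},\qquad\text{hence}\qquad\Psi(t)^{1/2}\le\Psi(0)^{1/2}+e^{K^-t}(2tE_F)^{1/2}.$$
Let $l\to\infty$. Then choose partitions $(A_j)$ of $F\cap B_R(x_*)$ and points $Q_j$ so that the simple maps equal to $Q_j$ on $A_j$ converge to $u$ in $L^2(F\cap B_R(x_*))$. Then $\Psi(0)\to0$. By the triangle inequality, $\Psi(t)$ tends to the left side of (12) with $F\cap B_R(x_*)$ in place of $F$. Finally let $R\to\infty$. ∎

## 4. The resolvent estimate

For $\varepsilon>0$ with $\varepsilon K^-<1$, put
$$R_\varepsilon=(1-\varepsilon\Delta)^{-1}=\int_0^\infty e^{-s}P_{\varepsilon s}\,ds,\qquad R^k_\varepsilon=(1+\varepsilon(k-\Delta))^{-1}.$$
The operator $R_\varepsilon$ has a symmetric probability kernel $r_\varepsilon$. Since $e^{t(\Delta-k)}$ is positivity preserving and dominated by $e^{-Kt}P_t$, the operator $R_\varepsilon^k$ has a nonnegative kernel $r^k_\varepsilon$.

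Fix $f\in\mathcal E$ and $\theta\in(0,1)$. For $v\in\mathcal E$ define
$$Tv(x)=\operatorname{bar}\nu_x,\qquad\nu_x=\int\big((1-\theta)\delta_{v(y)}+\theta\delta_{f(y)}\big)\,r_\varepsilon(x,y)\,dm(y).$$

**Lemma 8.** $Tv\in\mathcal E$, and $|dTv|\le R^k_\varepsilon\big((1-\theta)|dv|+\theta|df|\big)$.

*Proof.* The second moment of $\nu_x$ about $o$ is integrable in $x$. So $Tv\in L^2(X;Y)$ by (6).

Put $\mathcal H=\int_0^\infty e^{-s}H_{\varepsilon s}\,ds$. Then $\nabla R_\varepsilon h=\mathcal H\nabla h$, and (2) gives $|\mathcal HV|\le R^k_\varepsilon|V|$. It follows that there is a measurable field of linear contractions $W(x,y):T_y\to T_x$ with
$$\mathcal HV(x)=\int W(x,y)V(y)\,r^k_\varepsilon(x,y)\,dm(y);$$
compare [B]. To see this, let $\alpha,\beta$ be finitely supported rational sequences. On bounded rectangles consider the biadditive set function
$$A\times A'\mapsto\int_A\Big\langle\sum_i\alpha_ib_i,\ \mathcal H\Big(1_{A'}\sum_i\beta_ib_i\Big)\Big\rangle .$$
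It is dominated by $|\alpha||\beta|\,r_\varepsilon^k\,m\otimes m$. So it has a density with respect to $r_\varepsilon^k\,m\otimes m$ bounded by $|\alpha||\beta|$. These densities are bilinear in $(\alpha,\beta)$ outside a single null set, and they define $W$.

Let $\phi$ be 1-Lipschitz with $\phi(o)=0$, and put
$$h_\phi(x)=\int\phi\,d\nu_x=R_\varepsilon\big((1-\theta)\phi\circ v+\theta\,\phi\circ f\big)(x).$$
Then $|\langle\nabla h_\phi(x),w\rangle|\le N(x,w)$, where
$$N(x,w)=\int\Big((1-\theta)\,n_v\big(y,W(x,y)^*w\big)+\theta\,n_f\big(y,W(x,y)^*w\big)\Big)r^k_\varepsilon(x,y)\,dm(y).$$
This seminorm does not depend on $\phi$. Since $\|\pi^{1/2}W^*\|_{HS}\le\|\pi^{1/2}\|_{HS}$, Minkowski's inequality gives
$$\Big(\sum_iN(x,b_i(x))^2\Big)^{1/2}\le R^k_\varepsilon\big((1-\theta)|dv|+\theta|df|\big)(x). \tag{14}$$
The right side lies in $L^2$, and it also bounds $N(x,w)$ for $|w|\le1$.

Let $(\mu_j)$ be $W_1$-dense among the probability measures on $Y$ with finite first moment. Let $(\phi_l)$ be dense, for pointwise convergence, among the 1-Lipschitz functions vanishing at $o$. Kantorovich duality and the 1-Lipschitz property of barycentres give, for $P\in Y$,
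$$d(Tv(x),P)=\inf_j\Big(d(\operatorname{bar}\mu_j,P)+\sup_l\Big|h_{\phi_l}(x)-\int\phi_l\,d\mu_j\Big|\Big).$$
The finite maxima and minima converge in $L^2$ on bounded sets by dominated convergence. By (L), $Tv$ is Sobolev and $n_{Tv}\le N$. Now apply (14). ∎

**Theorem 9.** Let $X$ be RCD(K,∞) with $\mathrm{Ric}\ge k$, and let $Y$ be CAT(0). For $f\in\mathcal E$ and $\tau>0$ with $\tau K^-<1$,
$$|dJ_\tau f|\le R^k_\tau|df|\quad\text{a.e.}$$

*Proof.* Put $u=J_\tau f$ and $g=R_\tau^k|df|$. Take $\varepsilon<\tau$ with $2\varepsilon K^-<1$, and define $T$ with $\theta=\varepsilon/\tau$.

*Step 1: the iterates satisfy the bound.* The resolvent identity reads $g=R^k_\varepsilon((1-\theta)g+\theta|df|)$. Put $v_0\equiv o$ and $v_{n+1}=Tv_n$. Lemma 8 and induction give $|dv_n|\le g$ for all $n$.

*Step 2: a mean value inequality for $u$.* Let $\zeta\ge0$ be bounded with bounded support, and put $\eta=R_\varepsilon\zeta$. Then $\eta\in L^1\cap L^\infty$, and $|\nabla\eta|\in L^2\cap L^\infty$ by (B).

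For $\psi=d^2(u,P)$ we have $\psi\in L^1+L^\infty$ and $|\nabla\psi|\in L^1+L^2$. So (10) holds for this $\eta$, by cutoffs and dominated convergence. Each truncation $\min(\psi,l)$ lies in $\mathbb R+W^{1,2}$, and $\varepsilon\Delta\eta=\eta-\zeta$ has integral zero. Hence the left side of (10) equals $\varepsilon^{-1}\int\psi(\eta-\zeta)$. Since $\zeta$ is arbitrary,
$$R_\varepsilon\big((1-\theta)d^2(u,P)+\theta d^2(f,P)\big)\ge d^2(u,P)+\alpha,\qquad\alpha:=R_\varepsilon\big(2\varepsilon|du|^2+\theta d^2(u,f)\big). \tag{15}$$
By separability of $Y$, for a.e. $x$ this holds for all $P$ at once.

*Step 3: comparison with $Tv$.* Fix $v\in\mathcal E$ and such a point $x$. Sample $y$ from $r_\varepsilon(x,\cdot)m$. Let $(U,U')$ be $(u(y),v(y))$ with probability $1-\theta$, and $(f(y),f(y))$ otherwise. Put $p=u(x)$ and $q=Tv(x)$. Then $q$ is the barycentre of the law of $U'$. By (6), and by (15) with $P=q$,
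$$\mathbb E\,d^2(U',p)\ge d^2(p,q)+\mathbb E\,d^2(U',q),\qquad\mathbb E\,d^2(U,q)\ge d^2(p,q)+\alpha(x).$$
In the quadrilateral $p,U,U',q$ we have
$$d^2(U',p)+d^2(U,q)\le d^2(p,U)+d^2(U,U')+d^2(U',q)+d^2(q,p).$$
Combining the three inequalities gives
$$d^2(p,q)\le\mathbb E\,d^2(U,U')+\mathbb E\,d^2(U,p)-\alpha(x). \tag{16}$$

*Step 4: the error is $O(\varepsilon^{3/2})$.* Put $b=\|d(u,f)\|_2$. By (12),
$$a^2:=\iint d^2(u(x),u(y))\,r_\varepsilon(x,y)\le\frac{2\varepsilon E(u)}{(1-2\varepsilon K^-)^2}.$$
The triangle inequality gives $\iint d^2(u(x),f(y))\,r_\varepsilon(x,y)\le(a+b)^2$. Also $\int\alpha=2\varepsilon E(u)+\theta b^2$. Integrating (16), we obtain
$$\begin{aligned}\|d(u,Tv)\|_2^2&\le(1-\theta)\|d(u,v)\|_2^2+\big(a^2-2\varepsilon E(u)\big)+\theta(a^2+2ab)\\&\le(1-\theta)\|d(u,v)\|_2^2+C\varepsilon^{3/2},\end{aligned}$$
where $C$ is independent of $v$ and of small $\varepsilon$. Hence
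$$\limsup_n\|d(u,v_n)\|_2^2\le C\tau\sqrt\varepsilon.$$
Letting $\varepsilon\to0$ shows that $u$ is an $L^2$ limit of maps $v$ with $|dv|\le g$. Lemma 5 completes the proof. ∎

*Remark.* The harmonic map heat flow starting at $f\in\mathcal E$ is $u_t=\lim_nJ_{t/n}^nf$ [M]. Iterating Theorem 9 and applying Lemma 5 gives the nonlinear Bakry–Émery estimate $|du_t|\le e^{t(\Delta-k)}|df|$.

## 5. Proofs of Theorems 1 and 2

### Proof of Theorem 1

We may assume that $u\in\mathcal E$ minimizes energy on a ball $B$. Call a function *admissible* if it is nonnegative, Lipschitz, and supported in a concentric ball of smaller radius. Put
$$w=|du|,\qquad v=J_\tau u,\qquad r=d(u,v),\qquad g_\tau=R^k_\tau w .$$
By Theorem 9, $|dv|\le g_\tau$. By minimality of $v$, $\|r\|_2^2\le\tau E(u)$.

*Step 1: $r=o(\tau)$ inside $B$.* Let $\chi$ be admissible and put $\sigma=s\chi^2$. The map $[u,v]_\sigma$ is a competitor for $u$. The map $[v,u]_\sigma$ is a competitor for $v$, and its distance from $u$ is $(1-\sigma)r$. Add the two minimality inequalities, use (9), divide by $s$, and let $s\to0$. This gives
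$$\frac1\tau\int\chi^2r^2\le-\int\big(\chi^2|\nabla r|^2+2\chi r\langle\nabla\chi,\nabla r\rangle\big)\le\int|\nabla\chi|^2r^2 .$$
Apply this twice, with nested cutoffs. For every concentric ball $B'$ of smaller radius we obtain
$$\|r\|_{L^2(B')}=O(\tau^{3/2}). \tag{17}$$

*Step 2: first variation towards $v$.* Let $\eta$ be admissible. From $E(u)\le E([u,v]_{s\eta})$ and (7), letting $s\to0$,
$$0\le\int w\big(\eta(g_\tau-w)+r|\nabla\eta|\big).$$
By (17), $\liminf_{\tau\to0}\tau^{-1}\int\eta w(g_\tau-w)\ge0$. Now
$$w(g_\tau-w)\le g_\tau(g_\tau-w)=\tau g_\tau(\Delta-k)g_\tau.$$
Integrating by parts, we get
$$\limsup_{\tau\to0}\int\big(\eta|\nabla g_\tau|^2+g_\tau\langle\nabla\eta,\nabla g_\tau\rangle+k\eta g_\tau^2\big)\le0. \tag{18}$$

We have $g_\tau\to w$ in $L^2$. Taking $\eta=\chi^2$ in (18) and using Young's inequality shows that $\chi\nabla g_\tau$ stays bounded in $L^2$. So $w$ is Sobolev on every smaller concentric ball, and $\nabla g_\tau\rightharpoonup\nabla w$ there. Lower semicontinuity in (18) yields
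$$\int\big(\eta|\nabla w|^2+w\langle\nabla\eta,\nabla w\rangle+k\eta w^2\big)\le0 \tag{19}$$
for all admissible $\eta$. This is the asserted weak inequality. ∎

If $X$ is locally compact, a partition of unity extends (19) to all nonnegative $\eta\in\mathrm{Lip}_c(\Omega)$.

### Proof of Theorem 2

A complete, locally compact length space is proper. So in both cases (19) holds for every nonnegative Lipschitz $\eta$ with bounded support. For $\eta=\chi^2$ it reads
$$\int\big(|\nabla(\chi w)|^2+k\chi^2w^2\big)\le\int w^2|\nabla\chi|^2. \tag{20}$$
As in [SY], take $\chi=\min\{1,(2-d(x_*,\cdot)/R)^+\}$ and let $R\to\infty$. Since $w\in L^2$, we obtain $w\in W^{1,2}$ and $\int(|\nabla w|^2+kw^2)\le0$. By (3), $w=0$. Each function $d(u,P)$ then has zero gradient and is constant by (A). So $u$ is constant.

If $k=0$ and $m(X)=\infty$, then (3) holds, because no nonzero constant lies in $L^2$. ∎

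## 6. The equality case

In this section $X$ is a locally compact RCD(0,∞) space, so it is proper and geodesic. We first record three consequences of §2.1.

**(i)** Let $\psi$ be locally Lipschitz with $|\nabla\psi|\le C(1+d(x_*,\cdot))$. If $\Delta\psi\ge h$ weakly with $h$ bounded, then $P_t\psi\ge\psi+\int_0^tP_sh\,ds$. The same holds with equalities. This follows from (4), by testing with cutoffs of $\rho_s$.

**(ii)** The estimate $|\nabla P_tf|\le P_t|\nabla f|$ holds for all Lipschitz $f$, and (B) holds for the sum of a Lipschitz function and an $L^2$ function. To see this, truncate $f$ between $\pm(R-d(x_*,\cdot))^+$ and let $R\to\infty$.

**(iii)** If $f$ is Lipschitz and $P_tf=f$ for all $t$, then $\Delta f=0$ weakly. Indeed, for nonnegative $\eta\in\mathrm{Lip}_c$, (4) gives $\int_0^t\int\langle\nabla f,\nabla P_s\eta\rangle\,ds=0$. As $s\to0$, $\nabla P_s\eta\to\nabla\eta$ in $L^2$. The convergence also holds in $L^1$, because $|\nabla P_s\eta|\le P_s|\nabla\eta|$ and the latter converges in $L^1$. It follows that $\Delta f^2=2|\nabla f|^2$, and (i) gives
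$$P_t(f^2)-f^2=2\int_0^tP_s|\nabla f|^2\,ds. \tag{21}$$

In finite dimension the next lemma follows from the splitting theorem. We give a direct proof.

**Lemma 10.** Let $f$ be Lipschitz, with $P_tf=f$ for all $t$ and $|\nabla f|$ constant a.e. Then $f$ is affine along every geodesic.

*Proof.* We may assume $|\nabla f|=1$. Then $f$ is 1-Lipschitz and $P_t(f^2)-f^2=2t$. Apply (B) to $1_A+\lambda f$, with $A$ bounded. The terms in $\lambda^2$ cancel, so the terms linear in $\lambda$ must agree:
$$2t\langle\nabla P_t1_A,\nabla f\rangle=P_t(f1_A)-fP_t1_A. \tag{22}$$

Let $z$ be a midpoint of $x_0$ and $x_1$, with $L=d(x_0,x_1)>0$. Put $\delta=|f(x_0)+f(x_1)-2f(z)|$. We show that $\delta=0$. For $0<\epsilon<L/2$, put
$$\rho_i=P_t1_{B_\epsilon(x_i)},\qquad r=d(z,\cdot),\qquad\omega=\rho_0\rho_1e^{-r^2/t}.$$
By (22),
$$\big|2t\langle\nabla\rho_i,\nabla f\rangle-(f(x_i)-f)\rho_i\big|\le\epsilon\rho_i.$$
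The function $\omega$ is Lipschitz and $\omega,|\nabla\omega|\in L^1$. So $\int\langle\nabla\omega,\nabla f\rangle=0$ by (iii). Expanding this identity and using $|f-f(z)|\le r$, we obtain
$$\delta\int\omega\le\int(2\epsilon+6r)\,\omega. \tag{23}$$

Fix $a>0$. For small $t$, the Davies–Gaffney bound gives
$$\int_{\{r\ge a\}}r\omega\le ae^{-a^2/t}\int\rho_0\rho_1\le C\exp\Big(-\frac{a^2}t-\frac{(L-2\epsilon)^2}{8t}\Big).$$
Since $\rho_i(x_i)\to1$ as $t\to0$, the Harnack inequality applied at the points of $B_\epsilon(z)$ gives
$$\int\omega\ge C^{-1}\exp\Big(-\frac{\epsilon^2}t-\frac p{p-1}\cdot\frac{(L+2\epsilon)^2}{8t}\Big).$$
In both bounds $C$ is independent of $t$. If $\epsilon$ is small and $p$ is large in terms of $a$ and $L$, the ratio of the first integral to the second tends to $0$ as $t\to0$. Then (23) gives $\delta\le2\epsilon+6a$. Let $\epsilon\to0$ and then $a\to0$. ∎

### Proof of Theorem 3

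*Step 1: the energy density is constant.* The function $w=|du|$ descends to $X/\Gamma$, which is a proper space locally isomorphic to $X$. Inequality (19) with $k=0$ is local, so (20) holds on $X/\Gamma$. The cutoff argument gives $\nabla w=0$. Thus $|du|^2$ equals a constant $c$.

By (A) applied to the functions $d(u,y_j)$, the map $u$ has a $\sqrt c$-Lipschitz representative. If $c=0$, then $u$ is constant, and this is forced when $X/\Gamma$ has infinite measure. So assume $c>0$. Then a Borel fundamental domain $F$ has finite measure, and $E_F=c\,m(F)$.

*Step 2: equality in Lemma 7.* Put $D(x,y)=d^2(u(x),u(y))$. By (11) and (i), the continuous function
$$N_t^x=P_tD(x,\cdot)-D(x,\cdot)-2ct$$
is nonnegative. By (12), $\int_FN^x_t(x)\,dm(x)\le0$. The function $x\mapsto N_t^x(x)$ is continuous and $\Gamma$-invariant, so it vanishes identically.

The semigroup law gives $N^x_{t+s}(x)=P_sN^x_t(x)+N_s^x(x)$. So $P_sN_t^x(x)=0$, and positivity of the kernel gives $N_t^x\equiv0$. That is,
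$$P_tD(x,\cdot)=D(x,\cdot)+2ct\qquad\text{for all }x\text{ and }t. \tag{24}$$

*Step 3: Hilbert space coordinates.* Write $\pi_y=\pi_u(y)$. For fixed $x,x'$, a.e. $y$ and all $\xi\in T_y$,
$$|\langle\nabla_yD(x,y),\xi\rangle|\le2D(x,y)^{1/2}\,|\pi_y^{1/2}\xi|,$$
$$|\langle\nabla_yD(x,y)-\nabla_yD(x',y),\xi\rangle|\le2D(x,x')^{1/2}\,|\pi_y^{1/2}\xi|.$$
The second inequality follows from (5). Apply the Riesz representation theorem for $x$ in a countable dense set, and extend by continuity. For a.e. $y$ we obtain a map $Z_y:X\to(\ker\pi_y)^\perp$, measurable in $y$, with
$$|Z_y(x)|^2\le D(x,y),\qquad|Z_y(x)-Z_y(x')|^2\le D(x,x'). \tag{25}$$
For each $x$ it satisfies
$$\nabla_yD(x,y)=2\pi_y^{1/2}Z_y(x)\quad\text{for a.e. }y. \tag{26}$$

By the symmetry of $D$, (24) says that $\int D(x,y)p_t(z,x)\,dm(x)=D(z,y)+2ct$. As a function of $y$, the left side is a Bochner integral in $W^{1,2}$ of any ball. So we may take its gradient in $y$ under the integral. Do this for a countable dense set of pairs $(z,t)$, and use continuity. For a.e. $y$ we obtain
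$$P_tZ_y=Z_y\quad\text{for all }t. \tag{27}$$

*Step 4: $|Z_y(x)|^2=D(x,y)$.* Put
$$\Theta(s)=\int_F\int_X|Z_y(x)|^2p_s(x,y)\,dm(y)\,dm(x).$$
By (24) and (25), $\Theta(s)\le2sE_F$.

Partition $F_R=F\cap B_R(x_*)$ into finitely many Borel sets $A_j$ of diameter at most $\delta$, and choose $x_j\in A_j$. Use, in order, (24), then (4) and (26), and then Cauchy–Schwarz with (13) and (25):
$$\begin{aligned}2ct\,m(F_R)&=\sum_j\int D(x_j,\cdot)\,(P_t1_{A_j}-1_{A_j})\\&=-2\int_0^t\sum_j\int\big\langle Z_y(x_j),\pi_y^{1/2}\nabla P_s1_{A_j}(y)\big\rangle\,dm(y)\,ds\\&\le2\int_0^t\big(\Theta(s)^{1/2}+\delta E_F^{1/2}\big)\Big(\frac{E_F}{2s}\Big)^{1/2}ds.\end{aligned}$$
Let $\delta\to0$ and then $R\to\infty$. We get
$$2tE_F\le\int_0^t\big(2E_F\Theta(s)/s\big)^{1/2}ds.$$
The integrand is at most $2E_F$, so $\Theta(s)=2sE_F$ for a.e. $s$. Hence $|Z_y(x)|^2=D(x,y)$ a.e. on $F\times X$. The same argument applies to each translate of $F$. By continuity in $x$, for a.e. $y$,
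$$|Z_y(x)|^2=D(x,y)\quad\text{for all }x. \tag{28}$$
Call $y$ *good* if (25), (27) and (28) hold.

*Step 5: $Z_y$ is affine along geodesics.* Fix a good $y$ and put $f_i=\langle Z_y,b_i(y)\rangle$. These functions are Lipschitz and $P_t$-invariant. By (ii) and Jensen's inequality,
$$|\nabla f_i|^2\le P_s|\nabla f_i|^2. \tag{29}$$
Put $S=\sum_i|\nabla f_i|^2$. Sum (21) over $i$, and use (28) and (24). This gives $\int_0^tP_sS\,ds=ct$. By (29), $S\le c$, and the same identity then forces $S=c$ a.e.

The two sides of (29) therefore have the same sum over $i$. So (29) is an equality for every $i$. Thus $|\nabla f_i|^2$ is bounded and $P_s$-invariant. Such a function is constant, by (B) (extended to bounded functions by approximation) with $s\to\infty$. By Lemma 10, each $f_i$ is affine along every geodesic. Hence so is $Z_y$.

*Step 6: conclusion.* Let $z$ be a midpoint of $x$ and $x'$, and put
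$$h(y)=2D(x,y)+2D(x',y)-4D(z,y).$$
By (26) and Step 5, $\nabla h=0$ a.e., so $h$ is constant. By (28) and the parallelogram law, $h(y)=|Z_y(x)-Z_y(x')|^2$ for good $y$.

Let $y\to x$ through good points. Then $|Z_y(x)|\to0$ and $|Z_y(x')|^2\to D(x,x')$. So the constant is $D(x,x')$. Therefore, for every good $y$,
$$|Z_y(x)-Z_y(x')|=d(u(x),u(x'))\qquad\text{for all }x,x'\in X.$$

Fix one good $y$. Then $u(x)\mapsto Z_y(x)$ is a well-defined isometry from $u(X)$ onto $Z_y(X)\subset T_y$. Since $X$ is geodesic and $Z_y$ is affine along geodesics, $Z_y(X)$ is convex and $u$ maps constant-speed geodesics to constant-speed geodesics. ∎
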